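# The Bolza surface maximizes the determinant of the Laplacian in genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Strohmaier and Uski that the Bolza surface is the unique maximizer of the zeta-regularized determinant of the Laplacian among closed hyperbolic surfaces of genus two. It is therefore the unique maximizer among all genus-two metrics of the same area. We also prove that its period matrices are the only maximizers of the Petersson norm of Igusa's cusp form $\chi_{10}$.

## 1. Introduction

Osgood, Phillips and Sarnak [OPS] proved that, in a fixed conformal class and at fixed area, $\det\Delta$ is maximized exactly by the metrics of constant curvature. The global maximizer is the round sphere in genus zero and the hexagonal torus in genus one. To my knowledge, it has not been identified in any higher genus.

Let $B$ be the Bolza surface $y^2=x^5-x$ with its hyperbolic metric. The following was known in genus two.

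* Strohmaier and Uski [SU] computed $\det\Delta_B=4.72273\ldots$ and conjectured that this is the global maximum.
* Kalvin [K] found $\det\Delta_B$ in closed form. The surface $B$ is a critical point by symmetry [KKK, K].
* Klein, Kokotov and Korotkin [KKK] found numerically that $B$ maximizes
$$F(\Omega)=(\det\operatorname{Im}\Omega)^{5/2}\prod_{e\ \mathrm{even}}|\theta_e(\Omega)|,$$
which is a constant times $\|\chi_{10}\|^{1/2}$.
* De Oliveira [O] gave a computer-assisted proof that $B$ is a local extremum of certain thermal spectral sums. For $\det\Delta$, even local maximality rested on numerical evidence.

**Theorem 1.** *Every closed orientable hyperbolic surface $C$ of genus two satisfies*
$$\det\Delta_C\le\det\Delta_B,$$
*with equality only if $C$ is isometric to $B$. The maximum is nondegenerate.*

By [OPS], the same inequality and equality case hold for all smooth genus-two metrics of area $4\pi$. Kalvin's closed formula is thus the sharp constant. Since $\det\Delta_C$ is a fixed multiple of the Selberg zeta value $Z_C'(1)$, the Bolza surface also uniquely maximizes $Z'_C(1)$.

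**Theorem 2.** *The maximum of $F$ on the Siegel upper half-space is attained exactly at the period matrices of $B$.*

We write $-3\log\det\Delta$ as an energy of the six branch points on the sphere. It consists of the logarithmic energy, a Borchardt mean and a Liouville free energy. Global lower bounds force any competitor to lie near the regular octahedron (§§3–4). Local bounds that are exact at the octahedron finish the proof (§§5–7).

The smearing of charges in §3 follows an idea of Onsager and of Lieb and Narnhofer. The use of Hermite interpolation follows Yudin and Cohn–Kumar [CK]. No computer search is involved: all decimal constants can be checked with a calculator.

Besides the classical formulas of Polyakov and Thomae, we use one published result [KKK, §1; see also Y]. If $\omega_1,\omega_2$ are orthonormal holomorphic differentials, then the Bergman metric $|\omega_1|^2+|\omega_2|^2$, scaled to a fixed area, has
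$$\det\Delta_{\rm Berg}=\text{const}\cdot F^{1/3}.\tag{1}$$

## 2. Six points on the sphere

### Notation

Let $\sigma$ be normalized area on the unit sphere, and identify a density $\mu$ with the measure $\mu\,d\sigma$. Put $A(x,y)=1-x\cdot y$. In a stereographic coordinate,
$$A(\zeta,w)=\frac{2|\zeta-w|^2}{(1+|\zeta|^2)(1+|w|^2)}.$$
Write $L\mu=\int\log A(\cdot,y)\,d\mu(y)$ and $L(\mu,\nu)=\int L\mu\,d\nu$. Then $\nabla^2L\mu=\mu-\int d\mu$, and $L$ is negative definite on measures of mass zero.

Let $p=(p_1,\dots,p_6)$ be distinct points, let $P=\sum\delta_{p_i}$, and let $o$ denote the regular octahedron. Define
$$\mathcal D(p,\mu)=\tfrac12L(\mu,\mu)-\tfrac12L(P,\mu)-\int\mu\log\mu\,d\sigma,\qquad D(p)=\sup_\mu\mathcal D(p,\mu),$$
where $\mu$ runs over probability densities of finite entropy. The functional is strictly concave in $\mu$.

For a pair $c=\{i,j\}$ put $t_c=-p_i\cdot p_j$, $A_c=1+t_c$ and $\ell_c=\log A_c$. For each of the ten partitions $e$ of the points into two triples, put $y_e=\prod_{c\subset e}A_c^{1/4}$. The product is over the six pairs lying inside a triple.

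A *flag* $f=(c;c',c'')$ is a perfect matching with a distinguished pair $c$. There are 45 flags. Put
$$Y_f=(A_{c'}A_{c''})^{1/2}\prod_{|\tilde c\cap c|=1}A_{\tilde c}^{1/4}.$$
Thus $Y_f=y_ey_{e'}$, where $e,e'$ are the two partitions having $c'$ in one triple and $c''$ in the other.

The even subsets of $\{1,\dots,6\}$ modulo complement form a group $\mathbb F_2^4$, whose nonzero elements are the pairs. Define a vector $b$ indexed by this group:
$$b_0=\sum_ey_e^2,\qquad b_c=2\sum_{f=(c;\,\cdot,\cdot)}Y_f .$$
The Borchardt step is $b'_\psi=\frac1{16}\sum_\chi\sqrt{b_\chi b_{\chi+\psi}}$. It increases the geometric mean of the entries, and it decreases their arithmetic mean by the variance of $\sqrt b$. Under iteration all entries therefore tend to a common limit $M(b)$. The function $M$ is increasing and homogeneous of degree one. Also $\log M$ is convex in $(\log b_\chi)$, because each step preserves this property.

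Finally, put
$$E(p)=3\log2-\sum\ell_c,\qquad G(p)=3\log M(b)-\tfrac12\sum\ell_c-G_0,$$
with $G_0$ chosen so that $G(o)=0$. Note that $E(o)=0$.

**Proposition 3.** *If $C$ is the double cover of the sphere branched at $p$, then*
$$3\log\frac{\det\Delta_B}{\det\Delta_C}=\mathcal F(p):=G(p)+D(p)-D(o),\qquad \log\frac{F(B)}{F(C)}=\frac56\Big(G+\frac E{10}\Big).$$

*Proof.* A Möbius map with stretch factor $j$ multiplies $A(x,y)$ by $j(x)j(y)$. It changes $\log M$, $\sum\ell_c$ and $D$ by $1$, $5$ and $-\frac12$ times $\sum\log j(p_i)$, respectively. So both right sides are Möbius invariant, and we may take the covering map to be $\omega_2/\omega_1$.

The Bergman metric is then the pullback of a constant times the density $\nu=e^{-LP/2}/I$, where $I=\int e^{-LP/2}d\sigma$. With $Y=\operatorname{Im}\Omega$, Thomae's formula becomes
$$T_e:=\sqrt{\det Y}\,|\theta_e|^2=\text{const}\cdot I\,y_e .$$
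Hence $\log F=5\log I+\frac12\sum\ell_c+\text{const}$.

For $\lambda=(k,l)\in\mathbb Z^4$ let $Q(\lambda)=Y[k]+Y^{-1}[l+\operatorname{Re}\Omega\,k]$. For every half-integer characteristic $e=(\alpha,\beta)$, Poisson summation gives
$$2T_e=\sum_\lambda(-1)^{k\cdot l+2\beta\cdot k+2\alpha\cdot l}e^{-\pi Q(\lambda)/2}.$$
For a character $\chi$ of $\mathbb Z^4/2\mathbb Z^4$, put $\vartheta_\chi(s)=\sum\chi(\lambda)e^{-\pi sQ(\lambda)}$. This is positive, again by Poisson summation. The parallelogram law gives
$$\sum_eT_eT_{e+\chi}=4\vartheta_\chi(1)^2,\qquad \frac1{16}\sum_\chi\vartheta_\chi(s)\vartheta_{\chi+\psi}(s)=\vartheta_\psi(2s)^2 .$$
Since $\vartheta_\chi(s)\to1$ as $s\to\infty$, the product $I^2M(b)$ is a universal constant.

Let $\mu=e^\phi\nu$ be the probability density of the hyperbolic metric. The curvature equation reads $\nabla^2\phi=\mu-1$. This is the Euler–Lagrange equation of $\mathcal D$, so $\mu$ is the maximizer and
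$$D=\log I+\int(\tfrac12|\nabla\phi|^2-\phi)\,d\sigma+\text{const}.$$
The curvature form of the Bergman metric is $-\frac12$ times the pulled-back round area form. Polyakov's formula therefore gives
$$3\log(\det\Delta_C/\det\Delta_{\rm Berg})=-\int(\tfrac12|\nabla\phi|^2-\phi)\,d\sigma .$$
Combining these identities with (1) proves the proposition. ∎

### Moments

After a Möbius map we may assume $\sum p_i=0$, and **we assume this from now on**. Then $\sum_{j\ne i}t_{ij}=1$ for every $i$. Put
$$u=\sum t_c^2-3=\tfrac12\Big\|\sum p_ip_i^T-2\,\mathrm{Id}\Big\|^2\in[0,12],\qquad v=3-\sum t_c^3=\tfrac12\Big\|\sum p_i^{\otimes3}\Big\|^2\ge0 .$$
Cubic Hermite interpolation at $t=0,1$ gives
$$(1+t)\log(1+t)=t+\alpha_1t^2-\alpha_1't^3+S_1(t),\qquad-\log(1+t)=-t+\alpha_2t^2-\alpha_2't^3+S_2(t),$$
where
$$\alpha_1=5\log2-3,\quad\alpha_1'=3\log2-2,\quad\alpha_2=\tfrac52-3\log2,\quad\alpha_2'=\tfrac32-2\log2.$$
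Both functions have positive fourth derivative, so $S_1,S_2\ge0$. Summing over pairs,
$$\sum A_c\ell_c=6\log2+\alpha_1u+\alpha_1'v+\sum S_1(t_c),\qquad E=\alpha_2u+\alpha_2'v+\sum S_2(t_c)\ge0.\tag{2}$$

We shall use
$$h(s)=(1+s)\log(1+s)-s=s^2q(s),\qquad q(s)=\int_0^1\frac{1-r}{1+rs}\,dr .$$
The function $q$ is convex and decreasing, and $q(-1)=1$. For any probability average $\langle\cdot\rangle$, Gibbs' inequality states that
$$\log\langle e^\varphi\rangle\ge\langle(1+s)\varphi\rangle-\langle h(s)\rangle\qquad\text{if } s\ge-1,\ \langle s\rangle=0.\tag{3}$$

## 3. A global lower bound for $D$

Let $r=|\zeta|$ be the stereographic radius about a point, and let $r_0=3/8$. Put
$$\rho(r)=\frac{a(1+r^2)^2}{2r(1-ar)^2},\qquad\rho_*=\rho(r_0),\qquad k=(\rho-\rho_*)1_{r\le r_0},\qquad\kappa=\int k\,d\sigma .$$
The density $\rho$ is a hyperbolic cone metric: $\nabla^2\log\rho=\rho+2-\frac12\delta_0$. Its mass within radius $r$ is $ar/(1-ar)$. Choose $a$ so that $\rho_*+6\kappa=1$. Then
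$$a\approx0.318697,\quad\rho_*\approx0.71311,\quad\kappa\approx0.047815,\quad K_0:=\kappa(1-\kappa)\approx0.04553 .$$
The function $\rho$ decreases on $(0,r_0]$. The radial mass density of $k$ is $a(1-ar)^{-2}-2\rho_*r(1+r^2)^{-2}$. It is convex, hence at most $a(1-r/r_0)$.

Let $k_i$ be the copy of $k$ centred at $p_i$. Our test density is $\rho_p=\rho_*+\sum k_i$.

**Lemma 4.** *We have $D(o)\le\mathcal D(o,\rho_o)+0.0005$. The maximizer $\mu_o$ of $\mathcal D(o,\cdot)$ satisfies $|\log(\mu_o/\rho_o)|\le0.086$.*

*Proof.* The six caps about $o$ are disjoint. The function $Z=L\rho_o-\frac12LP-\log\rho_o+\text{const}$ is continuous, and it is harmonic in the caps. We have
$$e^{LP}=\prod_{i=1}^3(1-x_i^2)=\frac{4r^2|1-\zeta^4|^2}{(1+r^2)^6}\le\frac8{27}.$$
By Newton's theorem we can choose the constant so that, outside the caps,
$$Z=-(\tfrac12-\kappa)\Big(LP-\log\frac{4r_0^2}{(1+r_0^2)^6}\Big).$$
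Inside a cap it follows that $Z=-(1-2\kappa)\log|1-\zeta^4|$.

The caps have $\rho_o$-mass $0.8144$. On them $Z$ has mean zero and $|Z|\le0.0181$. Outside them $Z$ is subharmonic, so $-0.0672\le Z\le0.0181$. Comparing with the constant $-0.0125$ gives
$$\operatorname{Var}_{\rho_o}Z\le0.8144(0.0181^2+0.0125^2)+0.1857\cdot0.0547^2<0.00095 .$$
Bound $\frac12L(\mu,\mu)$ by its tangent at $\rho_o$ and apply (3). This gives
$$D(o)-\mathcal D(o,\rho_o)\le\log\langle e^{Z-\langle Z\rangle}\rangle_{\rho_o}\le0.515\operatorname{Var}Z<0.0005 .$$

Finally, $H=\log(\mu_o/\rho_o)-Z$ is continuous and satisfies $\nabla^2H=\rho_o(e^{Z+H}-1)$. The maximum principle gives $-\max Z\le H\le-\min Z$. Hence $|Z+H|\le\operatorname{osc}Z<0.086$. ∎

**Proposition 5.** *There is a function $\Pi\ge0$ such that*
$$D(p)-D(o)\ge K_0E-\sum\Pi(t_c)-0.0005 .$$
*It satisfies $\Pi\le S:=S_1/12+K_0S_2$ everywhere, $\Pi=0$ for $t\ge0$, and $\Pi\le0.03|t|^3$ for $-\frac12\le t\le0$.*

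*Proof.* Newton's theorem gives
$$L(k_i,\delta_{p_j})=\kappa\ell_{ij}+c_0+N_{ij},\qquad c_0=-\int\log(1+r^2)\,dk,$$
where $N_{ij}\ge0$ vanishes if $p_j$ is outside the cap about $p_i$. Similarly $L(k_i,k_j)\ge\kappa L(k_i,\delta_{p_j})+\kappa c_0$, with equality for disjoint caps.

Put $\Gamma(y,z)=\int_0^y\!\int_0^z(\rho_*+s+s')^{-1}ds\,ds'$. This is concave, hence subadditive, in each variable. So $\int\rho_p\log\rho_p$ exceeds its value for disjoint caps by at most $\sum_{i<j}\int\Gamma(k_i,k_j)\,d\sigma$. With Lemma 4 we obtain the stated inequality, where
$$\Pi(t_{ij})=(1-\kappa)N_{ij}+\int\Gamma(k_i,k_j)\,d\sigma .$$
The caps have angular radius $\vartheta_0=\arccos\frac{55}{73}$, so $\Pi=0$ for $t\ge-0.135$. In the remaining range we use $\Gamma(y,z)\le y\log(1+z/\rho_*)$.

*The range $-\frac34\le t\le-0.135$.* Here $N_{ij}=0$. Let $\vartheta=\arccos|t|$, and let $k^*$ be the value of $k$ at angular distance $\vartheta/2$. On the half of the overlap nearer to $p_i$ we have $k_j\le k^*$. The overlap lies in one half of the annulus $r'\le r\le r_0$ about $p_i$, where $r'=\tan\frac{\vartheta-\vartheta_0}2$. Hence
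$$\Pi\le k^*J(r'),\qquad J(r')=\int_{r'\le r\le r_0}\log(\rho/\rho_*)\,d\sigma .$$
The bound on the radial mass density gives $J(r')\le0.596(r_0-r')^2$. Integration by parts gives
$$J(0)\le\frac{2r_0^2}{1+r_0^2}-\frac32\log(1+r_0^2)-2a(r_0-\arctan r_0)<0.039 .$$

If $|t|\le\frac12$, then $k^*\le0.104$ and $r_0-r'\le0.659(|t|-0.135)$. So $\Pi\le0.027(|t|-0.135)^2\le0.03|t|^3$. For $t<0$ the power series of $S$ in $|t|$ has nonnegative coefficients, and
$$S\ge0.0064t^2+0.017|t|^3+0.018t^4\ge0.03|t|^3.$$
The rest of this range follows from monotonicity and the table.

| range of $-t$ | $k^*\le$ | $\Pi\le$ | $S\ge$ |
|---|---|---|---|
| $[0.50,0.56]$ | 0.139 | 0.00543 | 0.0056 |
| $[0.56,0.64]$ | 0.201 | 0.00784 | 0.0081 |
| $[0.64,0.75]$ | 0.338 | 0.01319 | 0.0132 |

*The range $A=1+t\le\frac14$.* Since $r\rho(r)$ increases, $1+k_j/\rho_*\le r_0/r\le(9/(32A(\cdot,p_j)))^{1/2}$ on the cap. The weighted AM–GM inequality then gives
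$$\log(1+k_j/\rho_*)\le(1-\kappa)\log\big(1+0.076/A(\cdot,p_j)\big).$$
Also $\int r^2dk\le ar_0^3/12\le0.0293\kappa$. Thus $-c_0\le0.0293\kappa$, and the $k_i$-mean of $A(\cdot,p_j)$ is at most $A+0.0586(1-A)$. Jensen's inequality gives
$$\Pi\le(1-\kappa)\Big(\int\log\big(A(\cdot,p_j)+0.076\big)dk_i-\kappa\log A-c_0\Big)\le K_0\log(1+0.14/A).$$
Both $S_1$ and $S_2-\log(1+0.14/A)$ decrease in $A$ on $(0,\frac14]$. At $A=\frac14$ they exceed $0.107$ and $-0.094$, respectively. Hence $\Pi\le S$. ∎

We conclude that
$$\mathcal F\ge\mathcal F^-:=G+K_0E-\sum\Pi(t_c)-0.0005.\tag{4}$$

## 4. Every competitor is near the octahedron

### A global lower bound for $G$

The function $t^\circ_c=t_c-\frac15$ has zero row sums. Define
$$N_f=\Big|\sum_{i\in c'}p_i-\sum_{i\in c''}p_i\Big|^2=4.8+2t_c^\circ-4t_{c'}^\circ-4t_{c''}^\circ,\qquad z_e=\sum_{c\subset e}t_c^\circ=1.8-\Big|\sum_{i\in T}p_i\Big|^2,$$
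where $T$ is either triple of $e$. Put $s_f=(4.8-N_f)/11.2\in[-1,\frac37]$. The mean of $s_f$ over the three flags at $c$ is $r_c=-t_c^\circ/16.8$. In this section brackets denote uniform averages.

**Lemma 6.** *Suppose $\gamma z_e\ge-1$ for all $e$. Put $c_1=\frac{23}{300}+0.048\gamma$ and $c_2=0.0576\gamma-0.008$. Then*
$$G\ge-0.287405-0.00034u+\sum(c_1A_c-c_2)\ell_c-2.76\langle h(s_f)\rangle-0.24\langle h(\gamma z_e)\rangle .$$

*Proof.* Define a probability vector by $\pi_0=0.08$ and $\pi_c=0.92(1+r_c)/15$, and put $\eta_\chi=16\pi_\chi-1$. Start from $\log M\ge\langle\log b'_\psi\rangle$. Applying (3) to $b'_\psi$ with $s=\eta_\chi+\eta_{\chi+\psi}$ gives
$$\log M\ge\sum\pi_\chi\log b_\chi-\langle h(\eta_\chi+\eta_{\chi'})\rangle_{\chi,\chi'} .$$
We have
$$h(\eta+\eta')-h(\eta)-h(\eta')=\eta\eta'\int_0^1\!\!\int_0^1h''(s\eta+s'\eta')\,ds\,ds'.$$
Since $\langle\eta\rangle=0$, we may replace $h''$ by its mixed second difference when averaging. As $\eta\ge-0.0654$, we have $h''''\le3.05$ on the relevant range. So
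$$\langle h(\eta+\eta')\rangle\le2\langle h(\eta)\rangle+0.763\langle\eta^2\rangle^2 .$$
Here $\langle\eta^2\rangle\le0.00574+0.000214u$, and
$$\langle h(\eta)\rangle=h_0+0.92\langle h(r_c)\rangle,\qquad h_0=0.08\log1.28+0.92\log\tfrac{368}{375}.$$

Now apply (3) to each $b_c$, with weights proportional to $1+s_f$, and to $b_0$, with $s=\gamma z_e$. Use the identities
$$\sum_f(16-N_f)\log Y_f=14\sum_c(6+A_c)\ell_c,\qquad\sum_{e\supset c}z_e=4t_c^\circ .$$
The result is
$$\begin{aligned}G+G_0\ge{}&2.76\log6+0.24\log10-6h_0+\sum(c_1A_c-c_2)\ell_c\\&-2.76\langle h(s_f)\rangle-0.24\langle h(\gamma z_e)\rangle-2.76\langle h(r_c)\rangle-2.29\langle\eta^2\rangle^2 .\end{aligned}$$
The first three terms total more than $5.483397$. Since $h(r_c)\le0.5082r_c^2$, the last two terms cost at most $0.000872+0.00034u$.

At the octahedron, $b_0=16$, $b_c=8$ on the three diagonals, and $b_c=4+4\sqrt2$ on the twelve edges. So $M\le\langle\sqrt b\rangle^2$ gives $G_0\le5.76993$. ∎

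### Localization

**Proposition 7.** *If $\mathcal F^-(p)\le0$, then $u+v\le0.141$ and $\frac32u+v\le0.158$.*

*Proof.* Let $2+\epsilon_1,2+\epsilon_2,2+\epsilon_3$ be the eigenvalues of $\sum p_ip_i^T$. Then $\sum\epsilon_k=0$ and $\sum\epsilon_k^2=2u$. Hence $\max\epsilon_k\le\sqrt{4u/3}$ and $w:=\sum\epsilon_k^3\le\frac2{\sqrt3}u^{3/2}$. The bound on the largest eigenvalue gives
$$s_f\ge-\tfrac27-\tfrac5{14}\sqrt{4u/3},\qquad-1.2-\sqrt{3u}\le z_e\le1.8.\tag{5}$$

View $t^\circ$ as a symmetric $6\times6$ matrix with zero diagonal. Its eigenvalues are $0,\ 1.2,\ 1.2$ and $-0.8-\epsilon_k$. Thus
$$T_3:=\sum_c(t_c^\circ)^3=1.44-0.6u-v,\qquad R_3:=\operatorname{tr}\big((t^\circ)^3\big)=1.92-4.8u-w .$$
Because the row sums vanish, every permutation-invariant cubic form in $t^\circ$ is a combination of $T_3$ and $R_3$. Evaluating at the octahedron and at two antipodal triple points gives
$$\sum(N_f-4.8)^3=-120T_3-96R_3,\qquad\sum z_e^3=4R_3-8T_3.$$
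Together with the corresponding quadratic identities, this yields
$$\langle s_f^2\rangle=\tfrac{15}{784}(2.4+u),\qquad\langle s_f^2(\tfrac37-s_f)\rangle=\frac{887.04+1051.2u+120v+96w}{45\cdot11.2^3},$$
$$\langle z_e^2\rangle=0.96+0.4u,\qquad\langle z_e^2(1.8-z_e)\rangle=2.112+2.16u-0.8v+0.4w .$$

Suppose $q(s)\le q(\frac37)+\beta(\frac37-s)$ on the range of $s_f$. By convexity this need only be checked at the left endpoint. Take $\gamma\ge\frac5{36}$, so that $c_1\ge\frac1{12}$ and $c_2\ge0$. The terms $S_1,S_2$ in (2) then absorb $\Pi$. Lemma 6 gives
$$\begin{aligned}\mathcal F^-\ge{}&-0.34378+(6c_1-3c_2)\log2+c_1(\alpha_1u+\alpha_1'v)+(c_2+0.0455)(\alpha_2u+\alpha_2'v)\\&-0.02362u-\beta R-0.24\langle h(\gamma z_e)\rangle,\end{aligned}$$
where $R=0.03873+0.0459u+0.00524v+0.00484u^{3/2}$.

First take $\gamma=\frac5{36}$ and $\beta=0.3915$, which are always admissible, and use $h(\gamma z)\le\gamma^2z^2$. This gives
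$$\mathcal F^-\ge-0.01682+0.0145u-0.0019u^{3/2}.$$
The right side is concave, and it is positive at $u=1.4$ and $u=12$. Hence $u<1.4$.

By (5), $\gamma=0.3$ is now admissible. If $q(s)\le q(0.54)+\beta'(0.54-s)$ on the range of $0.3z_e$, then
$$\mathcal F^-\ge0.00676+0.03812u+0.01346v-\beta R-\beta'R',$$
where $R'=0.01369+0.014u-0.00518v+0.003u^{3/2}$.

For $u\le1.4$ we may take $\beta=0.242$ and $\beta'=0.331$. Then
$$\mathcal F^-\ge-0.00715+0.0223u-0.0022u^{3/2},$$
which is positive on $[0.36,1.4]$. Hence $u<0.36$.

The optimal $\beta,\beta'$ for the intervals (5) are convex functions of $\sqrt u$, by the integral formula for $q$. Checking $\sqrt u=0$ and $\sqrt u=0.6$ shows that we may take
$$\beta=0.1612+0.05\sqrt u,\qquad\beta'=0.1616+0.075\sqrt u.$$
Therefore $0.01345v+0.0255u\le0.0017+0.003\sqrt u$. Maximizing the resulting quadratics in $\sqrt u$ gives both claims. ∎

Suppose the pairs with $t_c>\frac23$ form a perfect matching. We then call them *diagonals*, call the other twelve pairs *edges*, and put
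$$x^2=\sum_{\rm edges}t_c^2,\qquad d_k=1-t_{k\text{-th diagonal}},\qquad d=d_1+d_2+d_3 .$$
The definitions give
$$\sum_{\rm edges}t_c=d,\qquad\sum(2d_k-d_k^2)=x^2-u.\tag{6}$$
So $x=0$ only for the regular octahedron.

The vector $t-t(o)$ lies in the nine-dimensional space of functions on pairs with zero row sums. By symmetry, the orthogonal projection onto that space has diagonal entries $9/15$. Hence on every edge
$$t_c^2\le0.6\Big(x^2+\sum d_k^2\Big).\tag{7}$$

**Corollary 8.** *If $\mathcal F^-(p)\le0$, then the pairs with $t_c>\frac23$ form a perfect matching, and $x<0.377$.*

*Proof.* We have $\sum t_c^2(1-t_c)=u+v\le0.141$. So the pairs with $t\le\frac23$ contribute at most $0.423$ to $\sum t_c^2\ge3$. Hence at least three pairs have $t>\frac23$.

Suppose two of them share a point and have sum $2-s$. The other three entries in that row sum to $s-1$. The row then contributes at least $\frac49s+\frac13(1-s)^2\ge\frac8{27}$ to $u+v$, which is impossible. This gives the matching, and $x^2\le0.423$.

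By (6) and (7), $d\le0.6x^2$ and $|t_c|\le0.84x$ on edges. On diagonals $t^2\ge1-x^2$, so $t^2(1-t)\ge\frac12(1-t^2)(1-x^2)$. Summing over all pairs and using (6),
$$x^2(1.5-0.84x-0.5x^2)\le\tfrac32u+v\le0.158 .$$
The left side increases on $[0,0.66]$ and exceeds $0.158$ at $x=0.377$. ∎

## 5. A sharp local bound for $G$

In this section we assume only that the matching exists and that $x<0.377$. By (6) and (7),
$$d_k\le0.074,\qquad d\le0.52x^2,\qquad|t_c|\le0.79x<0.3\ \text{ on edges}.$$

Write the $k$-th diagonal as $p_{k,\pm}=\pm n_k+g_k$. Then $n_k\perp g_k$, $\sum g_k=0$ and $|g_k|^2=d_k/2$. On the edge joining $(i,\varepsilon)$ and $(j,\varepsilon')$ we have $t=t^{(1)}+t^{(2)}+t^{(3)}$, where
$$t^{(1)}=-\varepsilon\varepsilon'\,n_i\cdot n_j,\qquad t^{(2)}=-\varepsilon\,n_i\cdot g_j-\varepsilon'\,n_j\cdot g_i,\qquad t^{(3)}=-g_i\cdot g_j .$$
Extend these by zero on the diagonals. They are mutually orthogonal. Put $X_j=\|t^{(j)}\|^2$.

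The vector $t^{(1)}$ lies in the space $V_1=\{\varepsilon\varepsilon'\alpha_{ij}\}$. The vector $t^{(2)}$ lies in $V_2=\{\varepsilon\beta_{ij}+\varepsilon'\beta_{ji}:\sum_{j\ne i}\beta_{ij}=0\}$. Both spaces consist of functions with zero row sums. They are irreducible three-dimensional representations of the full octahedral group, and each occurs once in $\mathbb R^{15}$.

The least eigenvalue $\lambda$ of the Gram matrix $\mathcal N=(n_i\cdot n_j)$ is at least $1-0.1x-\sqrt{X_1/3}$. Also $X_2=4\sum(n_i\cdot g_j)^2\ge2\lambda d$. Using $X_2\sqrt{X_1}\le0.385x^3$, we obtain
$$d\le\frac{X_2}{2\lambda}\le\tfrac12X_2+0.22x^3.\tag{8}$$

**Proposition 9.** *For $0\le K\le0.05$,*
$$\begin{aligned}G+KE\ge{}&\Big(0.059+\frac K2\Big)x^2-\frac{0.068+K}3\sum_{\rm edges}t_c^3-0.025x^4\\&-(0.05+0.021x)X_1-(0.0391+0.0129x)X_2-(0.0093+0.49K)d .\end{aligned}$$

*Proof.* **A tangent plane.** Let $b^o$ be the Borchardt vector of the octahedron. By convexity, monotonicity and homogeneity, there is an octahedrally symmetric probability vector $m$ such that
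$$\log\frac{M(b)}{M(b^o)}\ge\sum m_\chi\log\frac{b_\chi}{b^o_\chi}.$$
To estimate $m$, start from such a vector at the second iterate $(b^o)''$ and pull it back twice by the weighted AM–GM inequality. One pullback is
$$m_\chi=\sum_\psi m'_\psi\frac{\sqrt{b_\chi b_{\chi+\psi}}}{16b'_\psi}.$$
The entries of $(b^o)'$ lie in $[9.6568,9.7427]$. So $16m'_\psi\ge9.6568/9.7427$, and then $m_\chi\ge0.01978\sqrt{b_\chi^o}$. Thus
$$m_0\ge0.0791,\qquad m_{\rm diag}\ge0.0559,\qquad m_{\rm edge}\ge0.0614.\tag{9}$$

Put $\hat\ell=\ell-\ell(o)$. Then $b_\chi/b^o_\chi=\langle e^{\varphi(\hat\ell)}\rangle_\chi$. Here $\varphi$ runs over the linear forms expressing $\log y_e^2$ or $\log Y_f$ in terms of $\ell$, and the weights are proportional to the terms of $b^o_\chi$. These weights are proportional to $(1^4,2^6)$ for $\chi=0$, to $(2,1,1)$ for a diagonal, and to $(\sqrt2,1,1)$ for an edge.

**The linear term.** Four of the partitions consist of two opposite faces. Their share of the weight is $\frac14$, $\frac12$ and $1-\frac1{\sqrt2}$ in the three cases. By (9) and $\sum m_\chi=1$, their total share $W$ lies in $[0.3235,0.3277]$. Counting pairs gives
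$$3\sum m_\chi\langle\varphi(\hat\ell)\rangle_\chi=\Big(\frac12+\frac W4\Big)\sum_{\rm edges}\ell_c+(1-W)\sum_k\log(1-d_k/2).$$
Subtract $(\frac12+K)\sum\hat\ell_c$. By (6) and $\log(1-d_k/2)\ge-0.51d_k$, the result is at least
$$(0.082-K)\sum_{\rm edges}(\ell_c-t_c)-(0.0093+0.49K)d.\tag{10}$$

**The gain over the linear term.** The invariant bilinear form
$$\mathcal Q(\xi,\xi')=\tfrac32\sum m_\chi\operatorname{Cov}_\chi(\varphi(\xi),\varphi(\xi'))$$
has $V_1$ and $V_2$ as eigenspaces. Evaluating it on the vectors with $\alpha_{12}=1$ and with $\beta_{31}=-\beta_{32}=1$ gives the eigenvalues
$$\lambda_1=\tfrac38\big(\tfrac14m_0+\tfrac12m_{\rm diag}+\sqrt2\,m_{\rm edge}\big)\ge0.05,\qquad\lambda_2=\tfrac3{16}\big(m_0+(20\sqrt2-24)m_{\rm edge}\big)\ge0.064 .$$

Take $\xi=0.05(t^{(1)}/\lambda_1+t^{(2)}/\lambda_2)$, so that $\|\xi\|^2\le X_1+0.611X_2$. Apply (3) to each $\langle\cdot\rangle_\chi$ with $s=\varphi(\xi)-\langle\varphi(\xi)\rangle_\chi$.

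We have $|s|\le\|\xi\|$. This follows from $\sum_e(\sum_{c\subset e}\xi_c)^2=4\|\xi\|^2$: for $\chi=0$ the mean $\langle\varphi(\xi)\rangle_0$ vanishes by symmetry, and for $\chi\ne0$ any two of the exponents differ by at most $\|\xi\|$. Hence $2q(s)\le1+0.42\|\xi\|$. The gain over the linear term is therefore at least
$$0.1\,(t^{(1)}+t^{(2)})\cdot\hat\ell-(1+0.42\|\xi\|)\mathcal Q(\xi,\xi).$$
Now $\mathcal Q(\xi,\xi)$ is at most $0.05X_1+0.0391X_2$, and also at most $0.05x\|\xi\|$. This accounts for the $X_1$ and $X_2$ terms in the proposition.

Next, $\|t^{(3)}\|\le d/\sqrt3\le0.301x^2$, and $\|t-\ell\|\le0.63\cdot0.79x^2$ on the edges. So
$$(t^{(1)}+t^{(2)})\cdot\hat\ell\ge\sum_{\rm edges}t_c\ell_c-0.25x^4.$$
Add (10), and use, with $a'=0.082-K$,
$$a'(\ell-t)+0.1\,t\ell=t^2\int_0^1\frac{0.1-a'r}{1+rt}\,dr\ge\Big(0.1-\frac{a'}2\Big)t^2-\Big(0.05-\frac{a'}3\Big)t^3 .$$
This proves the proposition. ∎

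Take $K=0.0455$. On edges with $t<0$ the cubic term absorbs $\Pi$, by Proposition 5. The other edges have $\sum t^3\le0.79x^3$. With (8) and $X_1+X_2\le x^2$, we obtain
$$G+K_0E-\sum\Pi(t_c)\ge x^2(0.0268-0.05x-0.025x^2).\tag{11}$$
The right side exceeds $0.0005$ on $[0.175,0.377]$. Together with Corollary 8, this shows that
$$\mathcal F^-(p)\le0\quad\Longrightarrow\quad x<0.175.\tag{12}$$

## 6. A sharp local bound for $D$

It remains to remove the loss $0.0005$. We do so by moving the six peaks of the exact Bolza density $\mu_o$.

**Proposition 10.** *There is a constant $K\in[0.025,0.044]$ such that, whenever $x<0.175$,*
$$D(p)-D(o)\ge KE-(0.787K-0.0088)(1.01d+0.27X_1).$$

*Proof.* **Positioning the octahedron.** Choose the axes of $o$ by the polar decomposition of $(n_1,n_2,n_3)$. Since $\lambda\ge0.88$,
$$\sum|p_i-o_i|^2=12-4\operatorname{tr}\mathcal N^{1/2}\le d+0.533\|\mathcal N-\mathrm{Id}\|^2,\qquad\|\mathcal N-\mathrm{Id}\|^2=\tfrac14\sum d_k^2+\tfrac12X_1 .$$
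Let $\vartheta_i$ be the angle between $o_i$ and $p_i$. Using (8),
$$\Theta^2:=\sum\vartheta_i^2\le1.01d+0.27X_1\le0.575x^2,\qquad\Theta<0.133.\tag{13}$$
Let $R_i(s)$, $0\le s\le1$, be the rotations carrying $o_i$ along the geodesic to $p_i$ at constant speed. Throughout this motion the six points remain more than $79.2^\circ$ apart.

**The test density.** Put $\rho_1=1.09\rho(0.3)\approx0.841$. By Lemma 4, $\mu_o\le\rho_1$ outside the caps $r\le0.3$, whose angular radius is less than $33.4^\circ$. Write
$$\mu_o=\rho_1-\omega+\sum f_i,$$
where $\omega=(\rho_1-\mu_o)_+$ and $f_i=(\mu_o-\rho_1)_+$ on the $i$-th cap. Let $\kappa_1$ be the mass of $f_i$ and $|\omega|$ the mass of $\omega$. Lemma 4 gives the following.

* We have $0\le\omega\le0.187$, and $\omega=0$ on the caps $r\le0.22$.
* We have $|\omega|=\rho_1-1+6\kappa_1$ and $0.0265\le\kappa_1\le0.0458$. In particular $|\omega|\le0.116$.
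* We have $f_i=\bar f_i+e_i$, where $\bar f_i=(\rho-\rho_1)_+$ is radial and $|e_i|\le0.09\rho$ on the cap.

All these densities are invariant under the quarter turn about $o_i$. Put $K=\kappa_1(1-\kappa_1)$, and use the test density
$$\mu_p=\rho_1-\omega+\sum R_i(1)f_i.$$
The moved peaks are disjoint and sit on a background at most $\rho_1$. The original peaks sit on a background equal to $\rho_1$. By convexity, $\int\mu_p\log\mu_p\le\int\mu_o\log\mu_o$.

So $D(p)-D(o)$ is at least the change, under the motion, of
$$\frac12\sum_{i\ne j}L(f_i,f_j-\delta_j)+\sum_iL(\omega,\tfrac12\delta_i-f_i),\tag{14}$$
where $\delta_i$ is the point mass at the $i$-th moving point.

Each error term below is a smooth function of the six displacement vectors. Its differential at zero vanishes, by the quarter-turn symmetries. Its change is therefore at most half the supremum of its second derivative in $s$.

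We bound these derivatives as follows. Suppose $U(\eta)=\frac12\int\log|1-z^4\eta^4|\,d\nu(z)$, with $\int|z|^4d|\nu|\le N$ and $|z\eta|^4\le y<1$. Along a spherical curve of speed at most $\alpha$ and acceleration at most $\alpha^2$, the chain rule gives
$$|U''|\le\alpha^2N\left(\frac{2|\eta|^2(3+y)}{(1-y)^2}\Lambda^2+\frac{2|\eta|^3(1+|\eta|)}{1-y}\Lambda\right),\qquad\Lambda=\frac{1+|\eta|^2}2.\tag{15}$$

**The first sum in (14).** Outside the $i$-th cap,
$$Lf_i=\kappa_1L\delta_i+\text{const}+U_i,\qquad U_i=\tfrac12\int\log|1-w^4/\zeta^4|\,de_i(w),$$
and $U_i$ is harmonic. Let $\bar\kappa$ be the mass of $\bar f_i$. By the mean value property, the sum equals
$$KE+\text{const}+\frac12\sum_{i\ne j}\Big(\int U_i\,de_j-(1-\kappa_1-\bar\kappa)U_i(p_j)\Big).$$
Apply (15) with $\eta=1/\zeta$, $N=1.71\cdot10^{-5}$, $y=(0.3|\eta|)^4$ and $\alpha=\vartheta_i+\vartheta_j$.

At $p_j$ we have $|\eta|\le1.21$, so $|U_i''|\le0.00041\alpha^2$. On the $j$-th cap we have $|\eta|\le2.37$, so $|U_i''|\le0.0192\alpha^2$. Also $\int|e_j|\le0.0096$ and $\sum_{i\ne j}(\vartheta_i+\vartheta_j)^2\le20\Theta^2$. The first sum thus changes by at least $KE-0.003\Theta^2$.

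**The second sum in (14).** For $|\zeta|<0.22$,
$$L\omega=\text{const}-|\omega|\log(1+|\zeta|^2)+\tfrac12\int\log|1-\zeta^4/w^4|\,d\omega(w),$$
and $\int|w|^{-4}d\omega\le0.187/0.22^2<3.87$. The cap $r\le0.1$ stays within $|\zeta|\le0.17$ as it moves. Split $\frac12\delta_i-f_i$ into three parts.

1. *The point mass and the part of $\bar f_i$ in $r\le0.1$.* Here $\nabla^2L\omega$ is constant, so these act as a single point mass of size in $[0,\frac12]$. Evaluating at $|\zeta|=\tan(\vartheta_i/2)$, the change is at least $-(|\omega|/8+0.0012)\vartheta_i^2$.

2. *The part of $e_i$ in $r\le0.1$.* It has total variation at most $0.003$. By (15), the integral term of $L\omega$ has second derivative at most $0.52\vartheta_i^2$ in absolute value. The term $|\omega|\log(1+|\zeta|^2)$ adds at most $0.09\vartheta_i^2$. The loss is at most $0.001\vartheta_i^2$.

3. *The part $f^{\rm out}$ of $f_i$ in $r>0.1$.* As in §3, its radial mass density is pointwise at most $1.09a(1-r/0.3)$, which gives $\|f^{\rm out}\|_2\le0.123$. Also $\|\omega-|\omega|\|_2\le0.187/2$. On harmonics of degree $n\ge1$, $L$ acts by $-1/(n(n+1))$, and the generator of the rotation has norm $n\vartheta_i$. The loss is at most $\frac12\cdot0.0935\cdot0.123\,\vartheta_i^2<0.0058\vartheta_i^2$.

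Altogether,
$$D(p)-D(o)\ge KE-(|\omega|/8+0.011)\Theta^2.$$
Finally $|\omega|/8+0.011\le0.787K-0.0088$, and (13) completes the proof. ∎

## 7. Proof of the theorems

**Theorem 1.** Suppose $\det\Delta_C\ge\det\Delta_B$, so that $\mathcal F(p)\le0$. By (4) and (12), the matching exists and $x<0.175$.

Add Propositions 9 and 10, using the constant $K$ of Proposition 10. Insert (8), $\sum t_c^3\le0.79x^3$ and $x<0.175$. The resulting lower bound is affine in $K$, so it suffices to evaluate it at the two endpoints:

| $K$ | lower bound for $\mathcal F$ |
|---|---|
| $0.025$ | $0.0651x^2-0.0567X_1-0.0577X_2$ |
| $0.044$ | $0.0728x^2-0.0607X_1-0.0699X_2$ |

Since $X_1+X_2\le x^2$, every configuration with $x<0.175$ satisfies
$$\mathcal F(p)\ge0.0029\,x^2 .$$
Thus $\mathcal F(p)\le0$ forces $x=0$. Then $p$ is a regular octahedron and $C=B$. By (13), the same inequality shows that the maximum is nondegenerate. ∎

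**Theorem 2.** The function $F$ vanishes on products of elliptic curves, and every other point of the Siegel half-space is the period matrix of a curve $C$. Suppose $F(C)\ge F(B)$. By Proposition 3, $G+E/10\le0$. Since $E\ge0$ and $\Pi\ge0$, this gives $G+K_0E-\sum\Pi(t_c)\le0$, and so $\mathcal F^-\le0$. Corollary 8 gives $x<0.377$, and then (11) forces $x=0$. ∎
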